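\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The sharp range of large global wave maps]{The sharp range of large global solutions\\ for the Wave--Map equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider corotational wave maps from $\R^{3+1}$ to $\Sf^3$ with smooth data which behave like $(a,b/r)$ at spatial infinity. We determine all pairs $(a,b)$ for which a global smooth solution exists, forward in time or in both time directions. In the interior of this range the solutions can be chosen stable in a scale invariant norm and, in the forward case, arbitrarily large in $L^\infty$. Chiodaroli and Krieger had obtained forward solutions in a thin strip inside the range. We also prove that every forward global solution of this class converges to a self--similar one. The obstruction to global existence comes from a universal bound $|u|<2.56$ inside light cones. The same bound shows that all finite energy data of non--zero degree blow up, as conjectured by Bizo\'n, Chmaj and Tabor.
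\end{abstract}

\maketitle

\section{Introduction}

\subsection{Corotational wave maps into $\Sf^3$}
A map $U$ from Minkowski space $\R^{3+1}$ to the unit sphere $\Sf^3\subset\R^4$ is a \emph{wave map} if it is a critical point of $\int\langle\partial_\mu U,\partial^\mu U\rangle$. Let $(t,r,\theta)\in\R\times[0,\infty)\times\Sf^2$ be polar coordinates. The map is \emph{corotational} if $U=(\cos u,\theta\sin u)$ with $u=u(t,r)$. The Cauchy problem then reads
\begin{equation}\label{eq:wm}
u_{tt}-u_{rr}-\frac2r u_r+\frac{\sin 2u}{r^2}=0,\qquad (u,u_t)|_{t=0}=(f,g).
\end{equation}
We call $u$, and likewise $f$ and $g$, \emph{smooth} if $u/r$ extends to a $C^\infty$ function which is even in $r$. In particular $u(t,0)=0$. The equation is invariant under $u\mapsto u(\lambda t,\lambda r)$, and the critical Sobolev space is $\dot H^{3/2}(\R^3)\times\dot H^{1/2}(\R^3)$. The conserved energy
\[
\frac12\int_0^\infty\big(r^2g^2+r^2(f')^2+2\sin^2f\big)\,dr
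\]
is supercritical. When it is finite, $f(\infty)=k\pi$ for an integer $k$, the \emph{degree} of the data.

\subsection{Homogeneous tails and self--similar profiles}
We say that smooth data have \emph{tail} $(a,b)\in\R^2$ if
\[
f(r)\to a,\qquad rf'(r)\to0,\qquad rg(r)\to b\qquad\text{as }r\to\infty .
\]
We measure perturbations in the scale invariant norm
\[
\|(f,g)\|:=\sup_{r>0}\big(|f|+r|f'|+r|g|\big).
\]
A forward global solution $u$ is \emph{stable} if for each $\delta>0$ there is $\eps>0$ such that all smooth data within distance $\eps$ of its data give a forward global solution $\wt u$ with $\sup_{t\ge0,\,r\ge0}|\wt u-u|\le\delta$. The perturbations need not decay, and they need not have a tail.

A function $u=Q(z)$ of $z=t/r$ solves the equation if and only if
\begin{equation}\label{eq:ode}
(z^2-1)\,Q''=\sin 2Q .
\end{equation}
Outside the light cone, the homogeneous data $(a,b/r)$ generate the solution $Q^{a,b}$ on $(-1,1)$ with $Q(0)=a$ and $Q'(0)=b$. It extends continuously to $z=\pm1$, and we put
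\[
\alpha_\pm=\alpha_\pm(a,b):=Q^{a,b}(\pm1).
\]
Inside the forward cone, the solutions which are smooth at $r=0$ form a family $Q_d$, $d\in\R$, with $zQ_d(z)\to d$ as $z\to\infty$. We call them \emph{expanders}, and we put
\[
\alpha(d):=Q_d(1),\qquad \alpha_*:=\max_{d\in\R}|\alpha(d)| .
\]
We will see in Section \ref{sec:ss} that the maximum exists, that $\pi/2<\alpha_*\le3\pi/4$, and that $(a,b)\mapsto(\alpha_+,\alpha_-)$ is a homeomorphism of $\R^2$.

\section{Background literature and main results}

Small data for \eqref{eq:wm} give global solutions \cite{Sid,STZ}. So do data which are small in a critical Besov space, which allows small tails \cite{Ger}. On the other hand, Shatah \cite{Sh} found a self--similar solution which blows up. Its profile is $Q_2=2\arctan(r/t)$, see \cite{TS}, and it is the first of a countable family \cite{Biz}. For the stability of this blow--up we refer to \cite{Don,Glo}. Dodson and Lawrie \cite{DL} proved that solutions with bounded critical norm scatter. On the basis of numerical experiments, Bizo\'n, Chmaj and Tabor \cite{BCT} conjectured that data of non--zero degree always develop singularities. We are not aware of an earlier proof.

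Our starting point is the work of Chiodaroli and Krieger \cite{CK}, which adapts a method of Krieger and Schlag \cite{KS}. They constructed smooth forward global solutions with infinite critical norm and arbitrarily large $L^\infty$ norm, stable under perturbations supported near the light cone. Their solutions are close to a small expander inside the cone. In our notation they require $|\alpha_+|\ll1$.

Two recent papers deal with large profiles. Bonk and Donninger \cite{BD} proved that the explicit profile, which is $Q_2$ in our setting, is asymptotically stable in all odd dimensions, for data posed on a hyperboloid inside the forward cone. Sanwal, Sch\"orkhuber and Wallauch \cite{SSW} proved stability results in the critical Sobolev space for smooth self--similar solutions in four space dimensions. All these results are perturbative, and they leave open which tails are compatible with global existence. Our main theorem answers this question for every tail.

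\begin{thm}\label{th:main}
Let $(a,b)\in\R^2$ and $\alpha_\pm=\alpha_\pm(a,b)$.
\begin{enumerate}
\item[(i)] There are smooth data with tail $(a,b)$ whose solution is smooth for all $t\ge0$ if and only if $|\alpha_+|\le\alpha_*$.
\item[(ii)] There are smooth data with tail $(a,b)$ whose solution is smooth for all $t\in\R$ if and only if $|\alpha_+|\le\alpha_*$ and $|\alpha_-|\le\alpha_*$.
\item[(iii)] Let $|\alpha_+|<\alpha_*$ and $M>0$. Any smooth data with tail $(a,b)$ can be changed on a bounded set so that the solution is forward global and stable, and
\[
\|f\|_{L^\infty(r\ge1)}>M .
\]
If also $|\alpha_-|<\alpha_*$, they can instead be changed on a bounded set so that the solution is global and stable in both time directions. In both cases the new data vanish near $r=0$.
\item[(iv)] If $|\alpha_+|=\alpha_*$, no forward global solution with tail $(a,b)$ is stable.
\end{enumerate}
\end{thm}

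For example, let us apply (iii) to data equal to $(0,b/r)$ for large $r$, where $b\ne0$ and $|\alpha_+(0,b)|<\alpha_*$. Then $f\in C_c^\infty(\R^3)$, while $\hat g(\xi)=cb|\xi|^{-2}+O(1)$ near $\xi=0$ and $\hat g$ decays rapidly. So the data tend to zero, have infinite critical norm, and lie in $\dot H^s\times\dot H^{s-1}$ for all $s>3/2$. These are the properties in the main theorem of \cite{CK}.

The size condition in (iii) cannot be imposed on solutions which are global in both directions. This follows from our second result. Let
\[
\Lambda:=\frac{\pi^2}{6}-1+\frac{\sqrt3}{2}+\frac\pi3=2.558\ldots<\frac{5\pi}6 .
\]

\begin{thm}\label{th:amp}
If $u$ is a smooth solution on the triangle $\{|t-t_0|+r\le r_0\}$, then $|u|\le\Lambda$ on this triangle. Consequently:
\begin{enumerate}
\item[(i)] if $|f(r_0)|>\Lambda$, the solution blows up at some time $t\in[-r_0,r_0]$;
\item[(ii)] all smooth data of finite energy and non--zero degree blow up in finite time, both in the future and in the past.
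\end{enumerate}
\end{thm}

Part (ii) is the conjecture of \cite{BCT}. Part (i) shows that the solutions of \cite{CK} with $M\ge\Lambda$ blow up in the past. Finally, we describe all forward global solutions which have a tail.

\begin{thm}\label{th:asy}
Let $u$ be a forward global smooth solution whose data have tail $(a,b)$. Then $\sup_{r\ge t}|u(t,r)-Q^{a,b}(t/r)|\to0$ as $t\to\infty$, and one of the following holds.
\begin{enumerate}
\item[(A)] There is $d$ with $\alpha(d)=\alpha_+$ such that $\sup_{r\le t}|u(t,r)-Q_d(t/r)|\to0$.
\item[(B)] $\alpha_+=\pm\pi/2$, and $\sup_{\eps t\le r\le t}|u(t,r)-\alpha_+|\to0$ for every $\eps>0$.
\end{enumerate}
In particular, a solution with smooth compactly supported data either blows up in finite positive time or satisfies $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{thm}

No bound on a critical norm is assumed here. Every expander occurs in (A), by Proposition \ref{p:construct}. Case (B) occurs for the static solution described in \cite{BCT}.

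Let us say what is not proved. All solutions and perturbations are corotational. Unlike \cite{BD}, we obtain no rate of convergence, and the norm $\|\cdot\|$ is not comparable with the Sobolev norms used in \cite{CK,SSW}. On the boundary $|\alpha_+|=\alpha_*$ we prescribe the tail only asymptotically. We do not claim that $\Lambda$ is optimal.

The method differs from that of \cite{CK}. We treat $r$ as the evolution variable, with Cauchy data on the axis. In this direction solutions never break down, which gives existence without any smallness. In this direction the equation also obeys a maximum principle, which is Theorem \ref{th:amp}.

Several ingredients are borrowed. The unknowns of Section \ref{sec:null} are modelled on Christodoulou's formulation of the spherically symmetric scalar field \cite{Chr}. Large outgoing waves were exploited by Beceanu and Soffer \cite{BS}. Our Lyapunov functional is a renormalized energy for the harmonic maps from hyperbolic space studied in \cite{CST}; a version of it appears in \cite{BCT}, and its monotonicity is analogous to that in \cite{AM}. The proof of Lemma \ref{l:noconc} follows the principle of Duyckaerts, Kenig and Merle \cite{DKM} that solutions which do not radiate are static. Two further borrowed arguments are indicated where they are used.

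The paper is organized as follows. Section \ref{sec:null} collects identities in null coordinates and solves the equation from the axis. Section \ref{sec:ss} studies \eqref{eq:ode}. Section \ref{sec:amp} contains the amplitude bound. In Section \ref{sec:construct} we construct global solutions with a given tail, and in Section \ref{sec:asy} we show that global solutions become self--similar. Section \ref{sec:stab} treats stability, and Section \ref{sec:proof} concludes the proofs.

\section{The equation in null coordinates}\label{sec:null}

\subsection{Basic identities}
We set $x=t-r$, $y=t+r$ and $R=y-x=2r$, and we use square brackets for functions expressed in the coordinates $x,y$. Let
\[
W:=Ru,\qquad p:=W_y=u+Ru_y,\qquad q:=-W_x .
\]
At $t=0$ we have $p=f+rf'+rg$ and $q=f+rf'-rg$. Time reversal exchanges $p$ and $q$. The equation becomes $W_{xy}=-R^{-1}\sin2u$, so that
\begin{equation}\label{eq:pu}
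p[x,y]=p[x_0,y]-\int_{x_0}^x\frac{\sin2u[x',y]}{y-x'}\,dx',\qquad u[x,y]=\frac1R\int_x^yp[x,y']\,dy' .
\end{equation}
In particular
\begin{equation}\label{eq:log}
\big|p[x,y]-p[x_0,y]\big|\le\log\frac{y-x_0}{y-x}\qquad(x_0\le x<y).
\end{equation}
We also have
\begin{equation}\label{eq:equi}
|p_x|\le R^{-1},\qquad\big|\partial_y(R^{-1}\sin2u)\big|\le(1+2|p-u|)R^{-2}.
\end{equation}
Hence a bound $|p|+|u|\le C+\log^+(1/R)$ makes $p-p[x_0,\cdot\,]$ Lipschitz on $\{R\ge\eps\}$, with a constant depending only on $C$ and $\eps$. This is our source of compactness. Under such a bound, locally uniform convergence of $p$ in $\{R>0\}$ implies that of $u$.

Multiplying the equation by $u_y$ and by $u_x$, we obtain
\begin{equation}\label{eq:stress}
\begin{split}
\partial_x\big(\tfrac12R^2u_y^2\big)+\partial_y\sin^2u&=-Ru_xu_y,\\
\partial_y\big(\tfrac12R^2u_x^2\big)+\partial_x\sin^2u&=Ru_xu_y .
\end{split}
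\end{equation}

Near the axis we use $Z:=p_y+2p/R=R^{-2}(R^2p)_y$. A direct computation gives
\[
Z_x=\frac{N}{R^2},\qquad N:=4(p-u)\sin^2u+2u-\sin2u .
\]
Note that $\partial_pN=4\sin^2u$ and $\partial_uN=4(p-u)\sin2u$, and that
\[
|N|\le C\min\big\{|u|+|p|,\ (|u|+|p|)^3\big\}.
\]
Integrating first in $x$ and then in $y$, we find
\begin{equation}\label{eq:duh}
p=p^0+\cT_{x_0}N,\qquad \cT_{x_0}N:=\frac1{R^2}\int_x^y(y'-x)^2\int_{x_0}^x\frac{N[x',y']}{(y'-x')^2}\,dx'dy' ,
\end{equation}
where, with $P:=p[x_0,\cdot\,]$,
\[
p^0=\frac1{R^2}\int_x^y(y'-x)^2Z[x_0,y']\,dy'=P(y)-\frac2{R^2}\int_x^y(y'-x)\frac{x-x_0}{y'-x_0}P(y')\,dy' .
\]
Thus $|p^0|\le2\sup_{x\le y'\le y}|P(y')|$. For $-1<\beta<2$ and any $x_0\ge-\infty$,
\begin{equation}\label{eq:T}
|N|\le R^{-\beta}\quad\Longrightarrow\quad|\cT_{x_0}N|\le\frac{R^{-\beta}}{(1+\beta)(2-\beta)} .
\end{equation}

We take the following local theory for granted, see e.g.\ \cite{ShSt}. The function $v=u/r$ solves the radial wave equation on $\R^{5+1}$
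\begin{equation}\label{eq:v}
v_{rr}+\frac4rv_r-v_{tt}=F(r,v):=\frac{\sin(2rv)-2rv}{r^3},
\end{equation}
where $F$ is a smooth function of $(r^2,v)$. Smooth solutions continue as long as $v$ is locally bounded. Away from the axis, $W$ solves a one--dimensional wave equation with a bounded Lipschitz nonlinearity. There the Cauchy problem, in either $t$ or $r$, and the Goursat problem are globally solvable. Hence smooth data have a maximal time $T_+\in(0,\infty]$ such that $u$ is smooth on $\{t\ge0,\ x<T_+\}$. If $T_+<\infty$, then $v$ is unbounded near the point $(T_+,0)$.

\begin{lem}\label{l:cont}
There is an absolute constant $\eps_0>0$ such that, if $T_+<\infty$, then $|p|>\eps_0$ at points of $\{x<T_+\}$ arbitrarily close to $(T_+,0)$.
\end{lem}

\begin{proof}
Otherwise $|p|\le\eps_0$, and so $|u|\le\eps_0$, on a set $\{x_0\le x<T_+,\ x\le y\le y_0\}$ with $x_0<T_+<y_0$. There $p^0=O(R)$, because $Z[x_0,\cdot\,]$ is bounded. For $x_1<T_+$ let $K<\infty$ be the supremum of $R^{-1/2}|p|$ over the part $x\le x_1$ of this set. On that part $|N|\le C\eps_0^2KR^{1/2}$, and \eqref{eq:T} gives $K\le C'+C\eps_0^2K$ with $C'$ independent of $x_1$. For small $\eps_0$ we conclude that $N=O(R^{3/2})$ on the whole set. Then $Z$ is bounded, $p=O(R)$, and $v$ is bounded, a contradiction.
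\end{proof}

\subsection{The exterior of the light cone}
For $0\le t\le r$, d'Alembert's formula reads $u=u^0-\cI[\sin2u]$, where
\begin{gather*}
Ru^0=yf(y)+|x|f(|x|)+\int_{|x|}^ysg(s)\,ds,\\
\cI[H]=\frac1R\iint_{-y'\le x'\le x,\ y'\le y}\frac{H[x',y']}{y'-x'}\,dx'dy' .
\end{gather*}
If $H$ depends only on $z$, then
\[
\cI[H]=\int_0^z\frac{z-z'}{1-z'^2}H(z')\,dz',
\]
since both sides solve the same linear Cauchy problem. The kernel is at most $1$. Taking suprema along the rays $z=\mathrm{const}$ and using Gronwall's inequality, we get for bounded continuous $\phi$
\begin{equation}\label{eq:gron}
|\phi|\le\eps+2\,\cI[|\phi|]\quad\Longrightarrow\quad|\phi|\le e^2\eps .
\end{equation}
On the light cone, \eqref{eq:pu} gives
\begin{equation}\label{eq:cone}
p[0,y]=(f+rf'+rg)(y)-\int_{-y}^0\frac{\sin2u[x,y]}{y-x}\,dx .
\end{equation}

\begin{lem}\label{l:ext}
Let $u$ and $\wt u$ be the solutions with smooth data $(f,g)$ and $(\wt f,\wt g)$.
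\begin{enumerate}
\item[(i)] $\sup_{0\le t\le r}|\wt u-u|+\sup_y|\wt p-p|[0,y]\le C\|(\wt f-f,\wt g-g)\|$.
\item[(ii)] If $f(r)\to a$ and $r^{-1}\int_0^rsg(s)\,ds\to b$, then $u-Q^{a,b}(t/r)\to0$ as $r\to\infty$, uniformly in $0\le t\le r$. If the data have tail $(a,b)$, then also $p[0,y]\to\alpha_+$ as $y\to\infty$.
\item[(iii)] Let $L\ge1$ and $\chi\in C_c^\infty(L,L+1)$, and let $\wt f=f+\chi$, $\wt g=g-r^{-1}(r\chi)'$. Then $\sup_y|\wt p-p|[0,y]\le C/L$, with $C$ independent of $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:gron} and \eqref{eq:cone}.

For (ii), let $Q=Q^{a,b}$, so that $Q=a+bz-\cI[\sin2Q]$. The hypotheses give $u^0-a-bz\to0$ uniformly as $r\to\infty$. The function $\phi=u-Q$ is bounded. By Fatou's lemma, $A(z):=\limsup_{r\to\infty}|\phi(zr,r)|$ satisfies $A(z)\le2\int_0^zA$, so $A=0$. The convergence is uniform because $\cI[|\phi|][x,y]\le\cI[|\phi|][0,y]$, which tends to $0$ by dominated convergence. If the data have a tail, the right side of \eqref{eq:cone} tends to
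\begin{equation}\label{eq:alphaplus}
a+b-\int_0^1\frac{\sin2Q(z)}{1+z}\,dz=Q(1)=\alpha_+ .
\end{equation}

In (iii) the quantity $f+rf'+rg$ is unchanged, and $\wt u^0-u^0=2|x|\chi(|x|)/R$ is supported in the strip $S=\{L\le-x\le L+1\}$. Let $\phi=(\wt u-u)-(\wt u^0-u^0)$. Then $|\sin2\wt u-\sin2u|\le2\cdot\mathbf 1_S+2|\phi|$. Since $R\ge2L$ on $S$, we have $\cI[\mathbf 1_S]\le1/(2L)$. So \eqref{eq:gron} gives $|\phi|\le C/L$, and we conclude by \eqref{eq:cone}.
\end{proof}

\subsection{Solving from the axis}

\begin{lem}\label{l:side}
Let $h$ be a $C^\infty$ function on an open interval $I$. There is a unique smooth solution on $\{x\le y:\ x,y\in I\}$ with $u_r(t,0)=h(t)$. The value $u[x,y]$ depends only on $h(t)$ for $x\le t\le y$.
\end{lem}

\begin{proof}
We solve \eqref{eq:v} with $v=h$ and $v_r=0$ at $r=0$. The linear part is the Euler--Poisson--Darboux operator, and the Riemann function for the unknown $r^2v$ is $(r^2+r'^2-(t-t')^2)/(2rr')$. The problem is therefore equivalent to
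\begin{multline*}
v(t,r)=\frac34\int_{-1}^1(1-s^2)h(t+rs)\,ds\\
+\frac{r^2}4\int_0^1\!\int_{|s|<1-\kappa}\kappa(1+\kappa^2-s^2)\,F\big(\kappa r,v(t+rs,\kappa r)\big)\,ds\,d\kappa .
\end{multline*}
The right side makes sense for both signs of $r$ and preserves evenness. For every $k$ it is a contraction on a ball of $C^k$ over a small square $\{|t-t_0|+|r|\le r_k\}$. The resulting local solutions agree by uniqueness. Away from the axis they extend to all $r$, with the same regularity and the stated domain of dependence, by the one--dimensional theory.
\end{proof}

\section{Self--similar solutions}\label{sec:ss}

We write $\omega:=z^2-1$. On each side of the light cone, \eqref{eq:ode} is equivalent to
\begin{equation}\label{eq:volt}
Q(z)=Q(z_0)+(z-z_0)Q'(z_0)+\int_{z_0}^z\frac{z-z'}{z'^2-1}\sin2Q(z')\,dz' .
\end{equation}
The kernel stays bounded up to $z=\pm1$. Hence solutions extend continuously to $z=\pm1$, their derivatives grow at most logarithmically there, and they depend analytically on their Cauchy data up to these endpoints. For $u=Q(z)$ we have $p=p_Q:=Q-(z-1)Q'$.

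We start outside the cone. Let $\cG\ge0$ be the Dirichlet Green function of $-d^2/dz^2$ on $(-1,1)$, and let $\sigma(e):=\sin\min\{e,\pi/2\}$. Then $|\sin2u-\sin2\wt u|\le2\sigma(|u-\wt u|)$, and $Q=Q^{a,b}$ satisfies
\begin{equation}\label{eq:dir}
Q(z)=\frac{1+z}2\alpha_++\frac{1-z}2\alpha_-+\int_{-1}^1\cG(z,z')\frac{\sin2Q(z')}{1-z'^2}\,dz' .
\end{equation}

\begin{lem}\label{l:homeo}
If $A\ge0$ is bounded and measurable, and
\[
A(z)\le\int_{-1}^1\cG(z,z')\frac{2\sigma(A(z'))}{1-z'^2}\,dz'\qquad(-1<z<1),
\]
then $A=0$. The map $(a,b)\mapsto(\alpha_+,\alpha_-)$ is a homeomorphism of $\R^2$.
\end{lem}

\begin{proof}
Since $\int\cG(z,z')\,dz=(1-z'^2)/2$, integration gives $\int A\le\int\sigma(A)$. But $\sigma(e)<e$ for $e>0$. So $A=0$ almost everywhere, and then everywhere. By \eqref{eq:dir} the map is therefore injective. It is continuous, and it is proper because $|\alpha_\pm-(a\pm b)|\le\log2$. We conclude by invariance of domain.
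\end{proof}

Inside the cone, Lemma \ref{l:side} with $h(t)=d/t$ gives a solution which is self--similar by uniqueness. This is the expander $Q_d$. The function $zQ_d$ is smooth in $1/z$ near $1/z=0$. It is analytic in $d$, since the contraction in Lemma \ref{l:side} is holomorphic in $h$. Thus $\alpha(d)$ is real analytic and odd. One checks that $Q_2=2\arctan(1/z)$, so $\alpha(2)=\pi/2$. In particular $\alpha(\cdot)$ is not constant, and its level sets are countable.

\begin{lem}\label{l:class}
For $d>0$ we have $0<Q_d\le3\pi/4$ on $[1,\infty)$. The only solutions of \eqref{eq:ode} on $(1,\infty)$ with $\sup|Q|<\pi$ are the expanders and the constants $\pm\pi/2$. The maximum $\alpha_*$ is attained, and the range of $\alpha(\cdot)$ is $[-\alpha_*,\alpha_*]$.
\end{lem}

\begin{proof}
With $z=\cosh s$, $s<0$, the equation becomes that of a damped pendulum,
\[
\ddot Q+\gamma\dot Q=\sin2Q,\qquad\gamma=\coth|s|>1 .
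\]
The function $H=\frac12\dot Q^2+\cos^2Q$ satisfies $\dot H=-\gamma\dot Q^2$. For $Q_d$ with $d>0$ it decreases strictly from $H(-\infty)=1$, so $0<Q_d<\pi$ up to $z=1$. The equation also prevents $|\dot Q_d|$ from reaching $1$. If $Q_d$ reaches $\pi/2$, then $H\le1/2$ from that moment on, and so $Q_d\le3\pi/4$.

Now let $\sup|Q|<\pi$. For $s\le-1$ we have $|\ddot Q|\le1+2|\dot Q|$, so $\dot Q$, $\ddot Q$ and $H$ are bounded there. Hence $\dot Q$ is square integrable and tends to $0$ as $s\to-\infty$. It follows that $Q$ tends to an equilibrium $c\in\{0,\pm\pi/2\}$. If $c=\pm\pi/2$, then $H(-\infty)=0$, which forces $Q\equiv c$.

If $c=0$, then $Q''=(2+o(1))z^{-2}Q$, and comparison with powers of $z$ gives $Q=O(z^{-3/4})$. So $Q$ solves a linear equation $\phi''=(2z^{-2}+O(z^{-7/2}))\phi$. The non--zero solutions of such an equation are asymptotic to non--zero multiples of $z^{-1}$ or $z^2$. Thus $zQ$ has a limit $d$. The difference $Q-Q_d=o(1/z)$ solves an equation of the same kind, and so it vanishes.

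Finally, any sequence of expanders has a subsequence whose Cauchy data at $z=2$ converge. The limit is an expander or $\pm\pi/2$, and the values at $z=1$ converge by \eqref{eq:volt}. Since $\alpha(\pm2)=\pm\pi/2$, the range of $\alpha(\cdot)$ is a compact symmetric interval.
\end{proof}

We call $Q_d$ \emph{linearly stable} if $\xi:=\partial_dQ_d$ is positive on $[1,\infty)$. Note that $\omega\xi''=2\xi\cos2Q_d$, and that $z\xi\to1$ as $z\to\infty$.

\begin{lem}\label{l:stable}
The expanders $Q_d$ with $|d|\le2$ are linearly stable, and $\alpha_*>\pi/2$. For every $\alpha\in(-\alpha_*,\alpha_*)$ there is a linearly stable expander with $\alpha(d)=\alpha$.
\end{lem}

\begin{proof}
By symmetry we consider $d\ge0$ and $\alpha\ge0$. For $d=0$, $\xi$ is convex, decreasing and positive. For $d>0$ we put
\[
Q=Q_d,\qquad w=-Q',\qquad\eta=\sqrt\omega\,w,\qquad B=\xi\eta'-\xi'\eta .
\]
Differentiating \eqref{eq:ode}, we find $\eta''=(2\omega^{-1}\cos2Q-\omega^{-2})\eta$. Hence
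\begin{equation}\label{eq:B}
B'=-\omega^{-3/2}\xi w,\qquad B(\infty)=0 .
\end{equation}
If $\xi(1)=0$, the Volterra equation for $\xi$ shows that $\xi'(1)$ exists and is not zero. Since $w=O(|\log(z-1)|)$ and $w'=O(1/(z-1))$, in that case $B(1+)=0$.

\emph{Step 1: $0<d\le2$.} Suppose that $Q_d\le\pi/2$, as is true for $d=2$. Then $Q_d$ is convex, so $\eta>0$. As long as $\xi>0$ on $(z,\infty)$, we have $B(z)>0$ and $(\xi/\eta)'=-B/\eta^2<0$. Therefore $\xi>0$ on $(1,\infty)$. Moreover $B(1+)>0$, so $\xi(1)>0$. It follows that $Q_{d'}\le Q_d$ for $d'$ slightly smaller than $d$. By continuity the argument covers all $d\in(0,2]$. This realizes all $\alpha\in[0,\pi/2]$, and $\alpha'(2)>0$ gives $\alpha_*>\pi/2$.

\emph{Step 2: the choice of $d$ for $\pi/2<\alpha<\alpha_*$.} Let $d=\inf\{d'>0:\alpha(d')>\alpha\}$. Then $d>2$ and $\alpha(d)=\alpha$. For large $n$ let $d_n$ be the smallest positive solution of $\alpha(d_n)=\alpha+1/n$, so that $d_n\downarrow d$. As $d'$ increases from $0$ to $d_n$, the graph of $Q_{d'}$ cannot touch that of $Q_{d_n}$ before $d'=d_n$. Indeed, a first contact is excluded at $z=\infty$ by $d'<d_n$, at $z=1$ by the choice of $d_n$, and in between by uniqueness for the ODE. Letting $n\to\infty$, we get
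\[
Q_{d'}\le Q:=Q_d\qquad(0\le d'\le d).
\]
In particular $\xi\ge0$, and so $\xi>0$ on $(1,\infty)$.

Let $z_0$ be the largest point where $Q=\pi/2$. We claim that $Q\ge\pi/2$ on $(1,z_0)$. Suppose that $Q(z_1)<\pi/2$ for some $z_1<z_0$, and take the smallest $d'>0$ with $\max_{z\ge z_1}Q_{d'}=\pi/2$. Then $d'\le d$, so this maximum is interior. This forces $Q_{d'}\equiv\pi/2$, which is absurd. Hence $w$ is non--decreasing on $(1,z_0)$ and positive on $[z_0,\infty)$.

\emph{Step 3: $\xi(1)>0$.} Suppose that $\xi(1)=0$. As in \cite{KLO}, we determine the direction in which the solution curve turns. By \eqref{eq:B}, $B$ is first non--decreasing and then decreasing, and it vanishes at both ends. So $B\ge0$, and $B>0$ for large $z$. Next, $Q_2\le Q\le3\pi/4$ and $\sin Q_2=2z/(1+z^2)\ge1/z$ imply $2\sin^2Q>z^{-2}$. Thus
\[
\big(z^{-2}(z\xi)'\big)'=\frac{2\xi}{z\omega}\big(z^{-2}-2\sin^2Q\big)<0 ,
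\]
and integration from infinity gives $(z\xi)'>0$.

Let $J=\int_1^\infty Q''\xi^3=-\int w'\xi^3=3\int w\xi^2\xi'$. From $\omega^{-1/2}B=\xi w'-\xi'w+z\omega^{-1}\xi w$ and \eqref{eq:B} we obtain
\[
\int\frac{B\xi^2}{\sqrt\omega}=-\frac43J-\int z\sqrt\omega\,\xi^2B'=-\frac43J+\int B\,(z\sqrt\omega\,\xi^2)' .
\]
All boundary terms vanish, by the behaviour at $1$ and $\infty$ noted above. Therefore
\[
\frac23J=\int_1^\infty\sqrt\omega\,B\,\xi\,(z\xi)'\,dz>0 .
\]
The function $\zeta=\partial_d^2Q_d$ satisfies $(\zeta'\xi-\zeta\xi')'=-4Q''\xi^3$, whence $\zeta(1)\xi'(1)=-4J$. Since $\xi'(1)>0$, we have $\alpha'(d)=0$ and $\alpha''(d)<0$. This contradicts $\alpha(d_n)>\alpha(d)$.
\end{proof}

\section{Large solutions: the amplitude bound}\label{sec:amp}

The value of $u$ at a point is an average of its values between that point and the axis, in the following sense.

\begin{lem}\label{l:mean}
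Let $u$ be a smooth solution on $\Delta=\{0\le x\le y\le1\}$, and let
\[
\kappa=\frac{y-x}{y(1-x)}=1-\frac{x(1-y)}{y(1-x)}\in[0,1],\qquad d\mu=\frac{dx\,dy}{y(1-x)} .
\]
Then
\begin{equation}\label{eq:mean}
u[0,1]=\int_\Delta(\sin2u+\kappa u)\,d\mu,\qquad\int_\Delta d\mu=\frac{\pi^2}6,\qquad\int_\Delta\kappa\,d\mu=1 .
\end{equation}
\end{lem}

\begin{proof}
We have $\kappa=1$ on the sides $x=0$ and $y=1$, and $\kappa=W=0$ on the side $x=y$. Moreover $\kappa_{xy}=y^{-2}(1-x)^{-2}$. Hence
\[
\partial_x(\kappa W_y)-\partial_y(\kappa_xW)=\kappa W_{xy}-\kappa_{xy}W=-\frac{\sin2u+\kappa u}{y(1-x)} .
\]
We integrate over $\Delta$. The corners on the axis do not contribute, since $W=O(R^2)$. The only boundary term is $-\int_0^1W_y[0,y]\,dy=-u[0,1]$. Finally,
\begin{gather*}
\int d\mu=\int_0^1\frac{-\log(1-y)}y\,dy=\sum_{n\ge1}\frac1{n^2},\\
\int\kappa\,d\mu=\int_0^1\frac{-\log(1-y)-y}{y^2}\,dy=\sum_{n\ge2}\frac1{n(n-1)} .\qedhere
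\end{gather*}
\end{proof}

\begin{prop}\label{p:amp}
A smooth solution on a triangle $\{x_0\le x\le y\le y_0\}$ satisfies $|u|\le\Lambda$.
\end{prop}

\begin{proof}
By the symmetry $u\mapsto-u$ it suffices to bound $u$ from above. If $\max u>\Lambda$, then $u$ takes some value $A\in(\Lambda,5\pi/6)$. Choose a point where $u=A$ with the smallest possible $R$. After a translation and a rescaling this point is $[0,1]$, and $u\le A$ on $\Delta$.

On $(-\infty,5\pi/6]$ the function $\sin2u+u$ is largest at $u=\pi/3$, where it equals $c_1=\sqrt3/2+\pi/3$. Therefore
\[
\sin2u+\kappa u=(1-\kappa)\sin2u+\kappa(\sin2u+u)\le1-\kappa+c_1\kappa\quad\text{on }\Delta .
\]
Now \eqref{eq:mean} gives $A\le\pi^2/6-1+c_1=\Lambda$, a contradiction.
\end{proof}

\section{From a self--similar solution to a smooth solution}\label{sec:construct}

\begin{prop}\label{p:construct}
Let $(a,b)\in\R^2$ and suppose that $\alpha_+=\alpha(d_+)$. There is a forward global smooth solution whose data vanish near $r=0$ and have tail $(a,b)$, and which equals $Q_{d_+}(t/r)$ for $t-r\ge2$. If also $\alpha_-=\alpha(d_-)$, it can be chosen smooth for all $t\in\R$ and equal to $Q_{d_-}(-t/r)$ for $t+r\le-2$.
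\end{prop}

\begin{proof}
For the two--sided statement, choose $h\in C^\infty(\R)$ with
\[
h=d_-/|t|\ \text{ for }t\le-2,\qquad h=0\ \text{ on }[-1,1],\qquad h=d_+/t\ \text{ for }t\ge2 .
\]
Let $u$ be given by Lemma \ref{l:side}. It vanishes near the origin, and it equals the two expanders in the stated regions.

For the forward statement, take instead $h=0$ for $t\le1$. The solution $\bar u$ of Lemma \ref{l:side} then vanishes for $y\le1$. On $\{x\le-1,\ y\ge0\}$ we replace it by the solution of the Goursat problem with $u=\bar u$ on $x=-1$ and $u[x,0]=\alpha_-\chi(x)$. Here $\chi$ is smooth, $\chi=0$ for $x\ge-2$, and $\chi=1$ for $x\le-3$. By uniqueness $u=\bar u$ for $-2\le x\le-1$. So $u$ is a smooth solution on $\{y\ge0\}$, which contains $\{t\ge0\}$.

It remains to identify the tail. We have $p[2,y]=p_{Q_{d_+}}[2,y]\to\alpha_+$ as $y\to\infty$. By \eqref{eq:log} and \eqref{eq:pu}, both $p[0,y]$ and $u[0,y]$ tend to $\alpha_+$. Similarly, in both cases, $q[x,0]$ and $u[x,0]$ tend to $\alpha_-$ as $x\to-\infty$. In the quadrant $x<0<y$,
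\[
u[x,y]=\frac{1+z}2u[0,y]+\frac{1-z}2u[x,0]+\frac1R\int_x^0\!\int_0^y\frac{\sin2u[x',y']}{y'-x'}\,dy'dx' .
\]
On functions of $z$ alone, the last integral operator is the one in \eqref{eq:dir}, because both solve the same linear Goursat problem. Let $Q=Q^{a,b}$. By Fatou's lemma, $A(z)=\limsup_{r\to\infty}|u(zr,r)-Q(z)|$ satisfies the hypothesis of Lemma \ref{l:homeo}. So $A=0$, and in particular $f(r)\to a$. Now \eqref{eq:cone} and \eqref{eq:alphaplus} give $f+rf'+rg\to a+b$. The same argument for $q$ gives $f+rf'-rg\to a-b$. Hence the tail is $(a,b)$.
\end{proof}

\section{From a global solution to a self--similar solution}\label{sec:asy}

\subsection{A Lyapunov functional}
Let $\Sigma=\{0<x\le1,\ y>x\}$, and give $C(\Sigma)$ the topology of locally uniform convergence. Fix $\alpha\in\R$. Consider $p\in C(\Sigma)$ with $|p-\alpha|\le\log(y/R)$, and let $u$ be its average as in \eqref{eq:pu}. Then
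\begin{equation}\label{eq:major}
|p-\alpha|+|u-\alpha|\le C\begin{cases}1+\log(x/R),&y\le2x,\\ (x/y)\log(y/x),&y\ge2x.\end{cases}
\end{equation}
We define
\begin{equation}\label{eq:L}
\begin{split}
\cL_p(x)&:=\int_x^\infty\Big(\frac{(p-u)^2}{2x}+\frac{\sin^2u-\sin^2\alpha}y\Big)dy\\
&\phantom{:}=\int_1^\infty\Big(u_z^2+\frac{2(\sin^2u-\sin^2\alpha)}{z^2-1}\Big)dz ,
\end{split}
\end{equation}
where in the last integral the cone $x=\mathrm{const}$ is parametrized by $z$. For $0<\mu\le1$ write $p^\mu[x,y]=p[\mu x,\mu y]$, so that $\cL_{p^\mu}(x)=\cL_p(\mu x)$. By \eqref{eq:major} and dominated convergence, $\cL_p(x)$ is bounded and jointly continuous in $(p,x)$.

Let $\cK_\alpha$ be the set of those $p$ which satisfy
\begin{equation}\label{eq:K1}
p[x,y]=\alpha-\int_0^x\frac{\sin2u[x',y]}{y-x'}\,dx'
\end{equation}
and, for all $0<x_1<x_2\le1$,
\begin{equation}\label{eq:K2}
\cL_p(x_2)+\int_{x_1}^{x_2}\!\int_x^\infty\frac{R^2(xu_x+yu_y)^2}{2x^2y^2}\,dy\,dx\le\cL_p(x_1) .
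\end{equation}
The derivatives are understood in the sense of distributions. The set $\cK_\alpha$ is invariant under $p\mapsto p^\mu$. It is compact, by \eqref{eq:equi} and weak lower semicontinuity.

If $p\in\cK_\alpha$ and $\cL_p(x_1)=\cL_p(x_2)$, then $u=Q(z)$ for $x_1\le x\le x_2$. By \eqref{eq:K1} and \eqref{eq:major}, $Q$ solves \eqref{eq:ode} on $(1,\infty)$ with $Q(1)=\alpha$.

\begin{lem}\label{l:comp}
Let $u_n$ be smooth solutions on $\{0\le x\le1,\ y\ge x\}$. Suppose that the functions $p_n[0,\cdot\,]$ are uniformly bounded and tend to $\alpha$ uniformly on $[\eps,\infty)$ for every $\eps>0$. Then a subsequence of $p_n$ converges in $C(\Sigma)$ to an element of $\cK_\alpha$.
\end{lem}

\begin{proof}
By \eqref{eq:log} we have $|p_n|+|u_n|\le C+2\log^+(1/R)$. So \eqref{eq:equi} gives a convergent subsequence, and the limit satisfies \eqref{eq:K1}. We divide the identities \eqref{eq:stress} by $x$ and by $y$ respectively, and add them. With $V=\sin^2u-\sin^2\alpha$, this gives for smooth solutions
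\[
\partial_x\Big(\frac{R^2u_y^2}{2x}+\frac Vy\Big)+\partial_y\Big(\frac{R^2u_x^2}{2y}+\frac Vx\Big)=-\frac{R^2(xu_x+yu_y)^2}{2x^2y^2} .
\]
We integrate this identity for $u_n$ over $\{x_1\le x\le x_2,\ x\le y\le Y\}$. The terms on the axis cancel, and on $y=Y$ we discard the non--negative term containing $u_x^2$. Then we let $n\to\infty$, and afterwards $Y\to\infty$. The remaining flux $\int V[x,Y]\,dx/x$ tends to $0$ by \eqref{eq:major}. This gives \eqref{eq:K2}.
\end{proof}

\subsection{No concentration at the axis}
The convergence in Lemma \ref{l:comp} ignores the axis. The next lemma shows that nothing is hidden there when the limit is regular.

\begin{lem}\label{l:noconc}
Let $u_n$ be smooth solutions on $D=\{-2\le x\le0,\ 0\le R\le2\}$. Suppose that $p_n\to0$ uniformly on $D\cap\{R\ge\delta\}$ for every $\delta>0$. Then $\sup_{0\le y\le2}|p_n[0,y]|\to0$.
\end{lem}

\begin{proof}
Suppose that the supremum is at least $\eps>0$ along a subsequence. We may assume that $\eps$ is as small as we please.

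\emph{Step 1: an ancient solution.} The compact set $\mathcal B_n=\{|p_n|\ge\eps\}\subset D$ lies in $\{0<R\le k_n^{-2}\}$ for some $k_n\to\infty$. Choose a point of $\mathcal B_n$ which maximizes $x+k_nR$, and let $x_n,R_n$ be its values of $x$ and $R$. Since $\mathcal B_n$ meets $x=0$, we have $x_n\ge-1/k_n$. We translate by $x_n$ and rescale by $R_n$, keeping the same notation. The chosen point becomes $[0,1]$, and by maximality
\[
|p_n[0,1]|\ge\eps,\qquad|p_n|<\eps\quad\text{where }x\le0\text{ and }R>1+|x|/k_n .
\]
The original cone $x=-1$ becomes a cone $x=a_n$ with $a_n\to-\infty$, and $p_n[a_n,\cdot\,]\to0$ locally uniformly. Following incoming rays back to $R=2+2|x|/k_n$ and using \eqref{eq:log}, we get
\[
|p_n|\le\eps+\log^+\frac{2+2|x|/k_n}R\qquad(a_n\le x\le0).
\]
The same bound, increased by $1$, holds for $|u_n|$. If $|y|\le L$, then $|x|\le R+L$, so both bounds are at most $C_L+\log^+(1/R)$. By \eqref{eq:equi} a subsequence converges locally uniformly on $\{x\le0,\ R>0\}$. We pass to the limit in \eqref{eq:pu} and \eqref{eq:duh} with $x_0=a_n$. The limit satisfies $|p[0,1]|\ge\eps$ and
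\begin{equation}\label{eq:anc}
|p|\le\eps+\log^+\frac1R,\qquad p=-\int_{-\infty}^x\frac{\sin2u[x',y]}{y-x'}\,dx',\qquad p=\cT_{-\infty}N .
\end{equation}

\emph{Step 2: decay.} For $R\ge1$ we have $|u|\le\eps+1/R$. Hence $|N|\le C\eps^2(|u|+|p|)$ for $R\ge1/\eps$, while $|N|\le C_\eps R^{-1/2}$ for $R\le1/\eps$. For $\tau>0$ the number $K_\tau=\sup|p|/(R^{-1/2}+\tau)$ is finite, and $|u|\le2K_\tau(R^{-1/2}+\tau)$. Thus \eqref{eq:T} gives $K_\tau\le C_\eps+C\eps^2K_\tau$. Letting $\tau\to0$, we get $|p|+|u|\le CR^{-1/2}$. Then $|N|\le CR^{-3/2}$, and another use of \eqref{eq:T} yields
\begin{equation}\label{eq:decay}
|p|\le CR^{-3/2},\qquad W=W_\infty(x)+O(R^{-1/2}),\qquad|u|\le C/R ,
\end{equation}
where $W_\infty(x)=\int_x^\infty p\,dy$. In particular the energy
\[
E(x)=\int_x^\infty\big(\tfrac12(p-u)^2+\sin^2u\big)\,dy
\]
is bounded. Its integrand has an integrable majorant which depends only on $R$.

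\emph{Step 3: the radiation dies out in the past.} Let $E^Y$ be the same integral over $x\le y\le Y$. The sum of the identities \eqref{eq:stress} gives, for the smooth solutions $u_n$ and $x_1<x_2$,
\[
\frac12\int_{x_1}^{x_2}(Ru_x)^2[x,Y]\,dx\le E^Y(x_1)-E^Y(x_2) .
\]
We use $Ru_x=W_x+u$ and the Cauchy--Schwarz inequality, and let $n\to\infty$ and then $Y\to\infty$. This gives
\[
|W_\infty(x_2)-W_\infty(x_1)|^2\le2(x_2-x_1)\big(E(x_1)-E(x_2)\big).
\]
So $E$ is non--increasing and has a finite limit $E_-$ at $-\infty$. By \eqref{eq:equi}, a subsequence of the translates $p[x-j,y-j]$ converges as $j\to\infty$, locally uniformly on the whole half--plane $R>0$. The limit $\wt p$ satisfies \eqref{eq:anc} and \eqref{eq:decay}. Its energy is identically $E_-$, and $\wt W_\infty$ is a constant $c$.

\emph{Step 4: rigidity.} Since $\wt u=c/R+O(R^{-3/2})$, the second formula in \eqref{eq:anc} gives $\wt p=-2c/R+O(R^{-3/2})$ for large $R$. By \eqref{eq:decay}, $c=0$. Therefore $|\wt u|\le CR^{-3/2}$ for all $R>0$, and
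\[
\wt W[x,y]=\int_y^\infty\!\int_{-\infty}^x\frac{\sin2\wt u[x',y']}{y'-x'}\,dx'dy' .
\]
It follows that $\wt W_x$ and $\wt W_y$ are $O(R^{-3/2})$, so $K:=\sup R^{5/2}|\wt u_t|$ is finite. Differentiating the last formula in $t$, we obtain
\[
R|\wt u_t|\le2K\int_R^\infty(s-R)s^{-7/2}\,ds=\frac8{15}KR^{-3/2}.
\]
Hence $K=0$ and $\wt u$ is static. A static solution satisfies
\[
\frac d{dr}\Big[r\big(\tfrac12r^2\wt u_r^2-\sin^2\wt u\big)\Big]=-\tfrac12r^2\wt u_r^2-\sin^2\wt u .
\]
Since $r\wt u_r=\wt p-\wt u$, the bracket vanishes at $r=0$ and at $r=\infty$. Thus $E_-=0$. Then $E\equiv0$, so $p=u=0$. This contradicts $|p[0,1]|\ge\eps$.
\end{proof}

\begin{lem}\label{l:strong}
In the setting of Lemma \ref{l:comp}, suppose that $p_n\to p_Q$ in $C(\Sigma)$ for an expander $Q$. Then $\sup_{y\ge1}|p_n-p_Q|[1,y]\to0$.
\end{lem}

\begin{proof}
Large values of $y$ are controlled by \eqref{eq:log} and the hypothesis on $p_n[0,\cdot\,]$. Near the axis, choose $\mu_n\to0$ so slowly that $p_n-p_Q\to0$ uniformly on $\{1/2\le x\le1,\ \mu_n^2\le R\le1\}$. Since $p_Q=O(R)$ there, Lemma \ref{l:noconc} applies to $u_n[1+\mu_nx,1+\mu_ny]$. It covers the remaining range $1\le y\le1+2\mu_n$.
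\end{proof}

\subsection{Convergence}

\begin{prop}\label{p:conv}
Let $u$ be a smooth solution on $\{0\le x\le y\}$ with $p[0,y]\to\alpha$ as $y\to\infty$. Then $|\alpha|\le\alpha_*$. As $\lambda\to\infty$, the functions $p^\lambda=p[\lambda\,\cdot,\lambda\,\cdot]$ converge in $C(\Sigma)$ to $p_Q$, where $Q(1)=\alpha$ and $Q$ is an expander or one of the constants $\pm\pi/2$. If $Q$ is an expander, then
\begin{equation}\label{eq:asymp}
\sup_{y\ge x}|p-p_Q|[x,y]\to0\qquad\text{as }x\to\infty .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{l:comp}, the set $\Omega$ of limit points of $p^\lambda$ as $\lambda\to\infty$ is a non--empty, compact, connected subset of $\cK_\alpha$. It is invariant under $\wt p\mapsto\wt p^{\,\mu}$ for $\mu\le1$. By Proposition \ref{p:amp}, its elements satisfy $|\wt u|\le\Lambda<\pi$. Let $\mathcal S$ be the set of solutions of \eqref{eq:ode} on $(1,\infty)$ with $|Q|\le\Lambda$ and $Q(1)=\alpha$. By Lemma \ref{l:class}, $\mathcal S$ consists of expanders and possibly one of the constants $\pm\pi/2$. So it is countable.

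We claim that $\cL_{\wt p}(1)$ is constant on $\Omega$. The argument is a standard one for asymptotically autonomous flows, see \cite{Ben}. If the claim fails, choose $c$ strictly between the minimum and the maximum of $\cL_{\wt p}(1)$ on $\Omega$, and different from the values of $\cL$ on $\mathcal S$. Extend $\wt p\mapsto\cL_{\wt p}(1)$ continuously from $\cK_\alpha$ to $C(\Sigma)$ by Tietze's theorem, and let $\ell(\lambda)$ be the value of the extension at $p^\lambda$. For all large $\lambda$,
\[
\ell(\lambda)\le c\quad\Longrightarrow\quad\ell(2\lambda)\le c .
\]
Otherwise some $\wt p\in\Omega$ would have $\cL_{\wt p}(1/2)\le c\le\cL_{\wt p}(1)$. By \eqref{eq:K2} it would be self--similar for $1/2\le x\le1$, with a profile in $\mathcal S$ and with $\cL=c$.

There are arbitrarily large $\lambda_0$ with $\ell(\lambda_0)<c$, so for one of them $\ell(2^j\lambda_0)\le c$ for all $j\ge0$. Hence every $\wt p\in\Omega$ has $\cL_{\wt p}(\mu)\le c$ for some $\mu\in[1/2,1]$. Then $\cL_{\wt p}(1)\le c$ on $\Omega$, contrary to the choice of $c$. The claim is proved.

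By invariance, $\cL_{\wt p}(x)$ is independent of $x$ for each $\wt p\in\Omega$. So $\Omega\subset\{p_Q:Q\in\mathcal S\}$. Being countable and connected, $\Omega$ is a single point. In particular $\mathcal S$ is not empty, and so $|\alpha|\le\alpha_*$. Finally, \eqref{eq:asymp} follows from Lemma \ref{l:strong}.
\end{proof}

\section{Stability}\label{sec:stab}

We say that $u$ is \emph{asymptotic to} an expander $Q$ if \eqref{eq:asymp} holds. We first show that a linearly stable expander is isolated in $\cK_\alpha$ for the uniform norm.

\begin{lem}\label{l:isol}
Let $Q$ be a linearly stable expander and $\alpha=Q(1)$. There is $\delta_0>0$ such that $p_Q$ is the only $p\in\cK_\alpha$ with $\sup_\Sigma|p-p_Q|\le\delta_0$.
\end{lem}

\begin{proof}
On a cone $x=\mathrm{const}$, let us view $\phi=u-Q$ as a function of $z$. Then $|\phi|\le\delta_0$ and $(z-1)|\phi'|\le2\delta_0$. By \eqref{eq:major}, $\phi(1)=0$ and $\phi'=O(|\log(z-1)|)$ near $z=1$. These bounds justify the integrations by parts below. Since $\xi$ is comparable to $1/z$ on $[1,\infty)$, Hardy's inequality for $\psi=\phi/\xi$, which vanishes at $z=1$, gives
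\begin{equation}\label{eq:coer}
\int_1^\infty\Big(\phi'^2+\frac{2\cos2Q}\omega\phi^2\Big)dz=\int_1^\infty\xi^2\psi'^2\,dz\ge c\int_1^\infty\frac{\phi^2}\omega\,dz
\end{equation}
with $c=c(Q)>0$. We expand \eqref{eq:L} around $Q$. The linear term vanishes by \eqref{eq:ode}, and we get
\begin{equation}\label{eq:min}
\cL_p(x)-\cL_{p_Q}\ge(c-C\delta_0)\int_1^\infty\frac{\phi^2}\omega\,dz .
\end{equation}

If $p$ is self--similar, then $\omega\phi''=(2\cos2Q+O(\delta_0))\phi$. Multiplying by $\phi/\omega$ and using \eqref{eq:coer}, we find $\phi=0$ for small $\delta_0$.

In general, let $\wt p\in\cK_\alpha$ be a limit point of $p^\mu$ as $\mu\to0$. Then $\cL_{\wt p}$ is identically equal to $\sup_x\cL_p(x)$. So $\wt p$ is self--similar, and by the previous case $\wt p=p_Q$. Thus $\cL_p(x)\le\cL_{p_Q}$ for all $x$, and \eqref{eq:min} gives $\phi=0$.
\end{proof}

\begin{prop}\label{p:stab}
Let $u$ be a forward global smooth solution whose data have a tail, and suppose that $u$ is asymptotic to a linearly stable expander $Q$. For every $\delta>0$ there is $\eps>0$ with the following property. If a solution $\wt u$ with smooth data satisfies $\sup_y|\wt p-p|[0,y]\le\eps$, then it is forward global and $|\wt u-u|\le2\delta$ on $\{x\ge0\}$. If moreover its data have the same tail as those of $u$, then $\wt u$ is asymptotic to $Q$.
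\end{prop}

\begin{proof}
\emph{Step 1: bounded ranges of $x$.} Fix $X>0$. On $\{0\le x\le X\}$ we have $|u|+|p|\le C_X\min\{R,1\}$. Let $\Pi(x)$ be the supremum of $|\wt p-p|[x',y]$ over $0\le x'\le x$ and $y\ge x'$. It is finite and continuous as long as $\wt u$ is smooth, and it also bounds $|\wt u-u|$. The formulas for $\partial_pN$ and $\partial_uN$ give
\[
|\wt N-N|\le C_X\min\{R,1\}^2\,\Pi+C\Pi^3 .
\]
Inserting this in \eqref{eq:duh}, we obtain
\[
\Pi(x)\le2\Pi(0)+C_X\int_0^x\Pi(x')\,dx'+C\Pi(x)^3 .
\]
We now use Gronwall's inequality, a continuity argument and Lemma \ref{l:cont}. They show that, if $\Pi(0)$ is small enough, then $\wt u$ is smooth for $x\le X$ and $\Pi(X)\le C_X'\Pi(0)$.

\emph{Step 2: large $x$.} Let $\alpha=Q(1)$. We may assume that $\delta\le\min\{\delta_0,\eps_0/2\}$. Choose $X$ such that $|p-p_Q|\le\delta/2$ for $x\ge X$. We claim that, for small $\eps$, the solution $\wt u$ is forward global and
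\begin{equation}\label{eq:trap}
\sup_y|\wt p-p_Q|[x,y]<\delta\qquad\text{for all }x\ge X .
\end{equation}
By Lemma \ref{l:cont}, $\wt u$ cannot break down while \eqref{eq:trap} holds. So if the claim fails, there are solutions $\wt u_n$ with $\sup_y|\wt p_n-p|[0,y]\to0$, and first values $x_n\ge X$ at which the supremum in \eqref{eq:trap} equals $\delta$. By Step 1, $x_n\to\infty$.

Lemma \ref{l:comp} applies to $\wt p_n[x_n\,\cdot,x_n\,\cdot]$. Any limit lies in $\cK_\alpha$ and is within $\delta$ of $p_Q$, so it equals $p_Q$ by Lemma \ref{l:isol}. Lemma \ref{l:strong} now gives $\sup_y|\wt p_n-p_Q|[x_n,y]\to0$, a contradiction. This proves \eqref{eq:trap}. Together with Step 1, it gives $|\wt u-u|\le2\delta$.

If the tails agree, then $\wt p[0,y]\to\alpha$ by Lemma \ref{l:ext}(ii). The limit provided by Proposition \ref{p:conv} lies in $\cK_\alpha$ and is within $\delta$ of $p_Q$. So it is $p_Q$.
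\end{proof}

By Lemma \ref{l:ext}(i), every solution $u$ as in Proposition \ref{p:stab} is stable.

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $u$ be forward global with tail $(a,b)$. By Lemma \ref{l:ext}(ii), $p[0,y]\to\alpha_+$, and Proposition \ref{p:conv} gives $|\alpha_+|\le\alpha_*$. Time reversal replaces $b$ by $-b$ and exchanges $\alpha_+$ with $\alpha_-$. This proves that the conditions in (i) and (ii) are necessary. They are sufficient by Proposition \ref{p:construct}, since the range of $\alpha(\cdot)$ is $[-\alpha_*,\alpha_*]$.

For (iii), Lemma \ref{l:stable} provides a linearly stable expander $Q$ with $Q(1)=\alpha_+$. Proposition \ref{p:construct} provides data $(f_0,g_0)$ with tail $(a,b)$ whose solution is asymptotic to $Q$. Let $(f_1,g_1)$ be any smooth data with the same tail. Let $\chi_0$ be a smooth cut--off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
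\[
(f,g)=\chi_0(r/L)\,(f_0,g_0)+\big(1-\chi_0(r/L)\big)(f_1,g_1).
\]
Since the tails agree, $\|(f-f_0,g-g_0)\|\to0$ as $L\to\infty$. Next we add the outgoing wave of Lemma \ref{l:ext}(iii), supported in $(L,L+1)$ and of height greater than $M+\sup|f|$. By Lemma \ref{l:ext}, these two changes alter $p[0,\cdot\,]$ by a quantity which tends to $0$ uniformly as $L\to\infty$. For large $L$, Proposition \ref{p:stab} shows that the new solution is forward global and asymptotic to $Q$. Hence it is stable. Its data have the required size, vanish near $r=0$, and equal $(f_1,g_1)$ for large $r$.

If also $|\alpha_-|<\alpha_*$, we start from the two--sided solution of Proposition \ref{p:construct} with both expanders linearly stable. We omit the outgoing wave and argue in both time directions.

For (iv), Lemma \ref{l:homeo} gives pairs $(a',b')$ arbitrarily close to $(a,b)$ with $|\alpha_+(a',b')|>\alpha_*$. Adding $(1-\chi_0(r))\big(a'-a,(b'-b)/r\big)$ to the data is then an arbitrarily small perturbation. By (i) it leads to blow--up.
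\end{proof}

\begin{proof}[Proof of Theorem \ref{th:amp}]
The bound is Proposition \ref{p:amp}, and (i) is the case $t_0=0$. For data of finite energy and degree $k$ we have $f(r)\to k\pi$ and
\[
\frac1r\int_0^rs|g(s)|\,ds\le r^{-1/2}\|sg\|_{L^2(ds)}\to0 .
\]
Since $Q^{k\pi,0}\equiv k\pi$, Lemma \ref{l:ext}(ii) gives $u(t,t)\to k\pi$ as $t\to\infty$. If $u$ is forward global, the bound with $t_0=r_0=t$ gives $|u(t,t)|\le\Lambda<\pi$. Hence $k=0$. The past is treated by time reversal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:asy}]
The statement for $r\ge t$ is Lemma \ref{l:ext}(ii), which also gives $p[0,y]\to\alpha_+$. By \eqref{eq:pu} and \eqref{eq:log},
\[
|u[x,y]-\alpha_+|\le\frac1R\int_x^y\Big(|p[0,y']-\alpha_+|+\log\frac{y'}{y'-x}\Big)dy' .
\]
The right side is uniformly small when $y$ is large and $x/y$ is small. Let $Q$ be the profile given by Proposition \ref{p:conv}. If $Q$ is an expander, this estimate and the average of \eqref{eq:asymp} give (A). If $Q=\pm\pi/2$, this estimate and the locally uniform convergence on $\Sigma$ give (B).

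Compactly supported data have tail $(0,0)$, so $Q^{a,b}=0$ and $\alpha_+=0$. By Lemma \ref{l:class}, $\alpha(d)=0$ only for $d=0$. Hence $\|u(t)\|_{L^\infty}\to0$ whenever $u$ is forward global.
\end{proof}

\end{document}
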